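# Optimal Mechanisms Under Unknown Beliefs via Lagrangian Duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** A designer knows the joint distribution of the agents' values, but not what the agents believe about each other. Chung and Ely showed that dominant-strategy auctions are optimal for her in the worst case when the distribution is regular. This fails in general, and the optimal mechanism has remained unknown. We solve the problem, to any desired accuracy, for finite quasilinear environments with private values. The best guarantee of a finite mechanism equals the Bayesian optimum under the least favorable beliefs. It is approached by mechanisms in which each agent submits a list of types, and one round of strict dominance suffices. A single linear program of explicit size yields both the mechanism and the beliefs. We prove corresponding minimax theorems for distinguishable interdependent values, and for private values under a common prior.

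## 1 Introduction

A designer who knows how values are distributed can proceed in two ways. She can adopt a model of the agents' beliefs and optimize against it. With correlated values this often extracts the entire surplus, through bets tuned to that model [Crémer and McLean, 1988]. Alternatively, she can insist on dominant strategies, which make beliefs irrelevant. The second approach is safe, but it restricts the mechanism without saying what is being optimized. Chung and Ely [2007] supplied the objective: maximize expected revenue under the worst beliefs. This paper solves the resulting problem.

**The Model.** Each agent knows his own payoff type. The designer knows the distribution of type profiles, which may be correlated, and the types may be multi-dimensional. Beliefs are either arbitrary or derived from an unknown common prior. There are two natural benchmarks. One is the most that a single mechanism can guarantee across all beliefs and all equilibria. The other is what the designer could earn under the least favorable beliefs if she knew them and could select the equilibrium. The first is at most the second.

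**Dominant Strategies and Their Limits.** Chung and Ely showed that dominant-strategy auctions are worst-case optimal for regular distributions, by constructing beliefs under which nothing does better. They also showed that such beliefs may fail to exist without regularity, or when a common prior is required. Chen and Li [2018] extended the positive result to environments whose binding constraints form a common tree, and found environments where other mechanisms do strictly better. Yamashita and Zhu [2022] studied the same question for interdependent values.

A parallel literature assumes only that agents avoid dominated actions. Yamashita [2015] derived upper bounds in that model and showed that second-price auctions and posted prices attain them in certain settings. Li and Dworczak [2021] showed that mechanisms without dominant strategies can be strictly better.

These results identify cases in which dominant strategies are or are not optimal. To our knowledge, the optimal guarantee in general was not known to equal the second benchmark, or even to be computable. The obstacle is that the revelation principle no longer applies. Indeed, exact implementation in undominated strategies can require arbitrarily many actions [Carroll, 2014].

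Brooks and Du [2020, 2024a] proved that the two benchmarks coincide for auctions and several other problems in a different model. There the agents share a common prior, and the adversary may hide an agent's own value from him. Their results do not apply when agents are sure to know their values.

**Multipliers as Beliefs.** Our method comes from the treatment of persuasion with payments by Dughmi, Niazadeh, Psomas and Weinberg [2019], which builds on Cai, Devanur and Weinberg [2016]. They move only the incentive constraints into the objective. When payments are unrestricted, every payment must then have coefficient zero. This determines the form of the multipliers and leaves a problem that is solved pointwise.

We apply this to a program indexed by *lists* of types. Without a common prior, its multipliers are the worst-case beliefs. With a common prior, the vanishing of the payment coefficients turns out to be Bayes' rule.

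Several other ingredients are borrowed:

- Reading beliefs from multipliers goes back to Chung and Ely.
- Following chains of improving actions appears in Yamashita [2015] and in the dual reductions of Myerson [1997] and Brooks and Du [2024b].
- Eliciting types with small probability, and fining the first agent to deviate, are due to Abreu and Matsushima [1992].

The main new step converts a solution of the list program, which is only a relaxation, into a finite mechanism of nearly the same value.

**Our Results.** Section 3 introduces the list program and shows that its dual solutions are type spaces. Section 4 works through an example. Our main result, Theorem 1 in Section 5, shows that the two benchmarks coincide for private values and arbitrary beliefs. It gives an approximately optimal mechanism in undominated actions, with an explicit bound on its size. A virtual-surplus formula for the optimal guarantee follows. So does a dichotomy: either some beliefs make dominant strategies nearly Bayesian optimal, or one finite mechanism beats them under all beliefs.

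Section 6 extends the minimax theorem to interdependent values whose types can be distinguished. Section 7 proves it for private values under a common prior, when the distribution has full support.

## 2 Preliminaries

**Environments.** There are $N$ agents and a finite set $\Omega$ of alternatives. Agent $i$ knows his payoff type $t_i$, which lies in a finite set $T_i$. The profile $t\in T=\prod_iT_i$ has distribution $\mu$. Agent $i$ values alternative $\omega$ at $v_i(\omega,t)\in[-1,1]$, and the designer values it at $w(\omega,t)\in[0,1]$. Revenue maximization is the case $w=0$. Some alternative $\omega_0$, such as not selling, is worth zero to every agent at every $t$.

Values are *private* if $v_i(\cdot,t)$ depends only on $t_i$ and distinct types have distinct value vectors. In that case we may write $t_i$ for $t$ in agent $i$'s payoffs, and we define
$$\gamma=\min\Big\{1,\ \min_{i,\ t_i\ne t_i'}\frac{\|v_i(\cdot,t_i)-v_i(\cdot,t_i')\|_2^2}{4|\Omega|}\Big\}>0 .$$

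**Outcomes and payments.** An outcome $o=(q,p)$ consists of a lottery $q$ over $\Omega$ and prices $p_i\ge -B$. Here $B\in[2,\infty]$ caps subsidies, and $B=\infty$ is the standard model with unrestricted payments. Extending $v_i$ and $w$ linearly to lotteries, the payoffs of agent $i$ and of the designer are
$$u_i(o,t)=v_i(q,t)-p_i,\qquad W(o,t)=w(q,t)+\sum_ip_i .$$
We identify a random outcome with its average. The *null outcome* is $\omega_0$ with zero prices. Throughout, $\Lambda=N+1$.

**Mechanisms.** A mechanism gives each agent a finite set of actions and maps action profiles to outcomes. Participation is voluntary: each agent must have a *safe* action, which gives him nonnegative utility whatever the types and the other agents' actions.

**Type spaces.** A type space $I$ gives each agent a finite set of signals. Each signal specifies a payoff type and a belief about the other agents' signals. The type space also specifies the true distribution $f$ of signal profiles, under which payoff types have distribution $\mu$. The designer's payoff is computed under $f$. We say that $I$ has a *common prior* if every signal of positive probability has the belief obtained by conditioning $f$.

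Let $\mathrm{OPT}(I)$ be the supremum of the designer's payoff over direct mechanisms on $I$ that are Bayesian incentive compatible (BIC) and interim individually rational (IR) for every signal. Define
$$V=\inf_I\mathrm{OPT}(I),\qquad V^{\rm cp}=\inf_{I\text{ with a common prior}}\mathrm{OPT}(I).$$

**Guarantees.** Let $G(M)$ be the infimum of the designer's payoff from mechanism $M$ over all type spaces and all Bayes–Nash equilibria. Let $G^{\rm cp}(M)$ be the same infimum over type spaces with a common prior.

With private values, call an action *dominated* for $t_i$ if some other action is strictly better for $t_i$ against every profile of opposing actions. Define
$$G^{\rm ud}(M)=\sum_t\mu(t)\min\{W(M(a),t):\ \text{each } a_i \text{ is undominated for } t_i\}.$$

**Observation 1.** For every mechanism $M$, we have $G(M)\le V\le V^{\rm cp}\le\Lambda$ and $G^{\rm cp}(M)\le V^{\rm cp}$. With private values, $G^{\rm ud}(M)\le G(M)$.

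*Proof.* On every type space an equilibrium exists, since the game among signals is finite. Its outcome, as a function of the signals, is a BIC direct mechanism. It is IR because safe actions are available. Under complete information IR gives $p_i\le 1$, so $V^{\rm cp}\le\Lambda$. Finally, dominated actions are never played in equilibrium. ∎

## 3 Lagrangian Duality and Beliefs

This section allows interdependent values.

### 3.1 A linear program over lists

A *list* for agent $i$ is a finite sequence of his payoff types. Until Section 7, consecutive entries must differ. For a list $s_i$, we write:

- $|s_i|$ for its length and $e(s_i)$ for its last entry;
- $s_i^-$ for the list with the last entry removed;
- $s_it_i$ for the list with $t_i$ appended.

For a profile of lists, $e(s)=(e(s_1),\dots,e(s_N))$.

One should think of the empty list as the safe action, and of $s_it_i$ as an action that type $t_i$ likes at least as much as $s_i$, whatever he believes.

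Fix $L$, and let $S$ be the set of profiles of nonempty lists of length at most $L$. The variables are outcomes $m(s)=(q(s),p(s))$ for $s\in S$ and real numbers $\lambda(t)$. By convention, $m$ is null whenever some list is empty.
$$
\begin{aligned}
\max\quad&\sum_t\mu(t)\lambda(t)&&(\mathrm{LP}_L)\\
\text{s.t.}\quad&\lambda(e(s))\le W(m(s),e(s))&&\forall s\in S,\\
&u_i(m(s),e(s))\ge u_i(m(s_i^-,s_{-i}),e(s))&&\forall i,\ s\in S.
\end{aligned}
$$
The null mechanism is feasible. The constraints for lists of length one force $\lambda(t)\le\Lambda$. The program therefore has an optimal value $V_L\in[0,\Lambda]$, which is nonincreasing in $L$.

**Observation 2 (Payment identity).** Some optimal solution satisfies every incentive constraint with equality. For this solution and all $i$, $s$ and $t$,
$$u_i(m(s),t)\le H(|s_i|),\qquad\text{where } H(\ell)=1+\min\{B,2\ell\}.$$

*Proof.* Let $s^k$ be the profile $s$ with $s_i$ cut to its first $k$ entries. Summing the incentive constraints along these prefixes gives
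$$p_i(s)\le\sum_{k=1}^{|s_i|}\Big[v_i\big(q(s^k),e(s^k)\big)-v_i\big(q(s^{k-1}),e(s^k)\big)\Big].$$
Raise every price to this bound. The incentive constraints become tight, and the other constraints still hold. Now $p_i(s)\ge-\min\{B,2|s_i|\}$. ∎

### 3.2 The partial Lagrangian

Assign multipliers $f(s)\ge0$ to the first family of constraints and $\beta_i(s)\ge0$ to the second. Feasibility of outcomes stays in the primal. The resulting Lagrangian is
$$
\begin{aligned}
\mathcal L(m,\lambda)={}&\sum_t\lambda(t)\Big(\mu(t)-\sum_{s:\,e(s)=t}f(s)\Big)+\sum_sf(s)W(m(s),e(s))\\
&+\sum_i\sum_s\beta_i(s)\Big[u_i(m(s),e(s))-u_i(m(s_i^-,s_{-i}),e(s))\Big].
\end{aligned}\tag{1}
$$

**Proposition 1 (Multipliers are beliefs).** For every $L$ there is a type space $I_L$, whose signals are the nonempty lists of length at most $L$, with $\mathrm{OPT}(I_L)\le V_L$. In particular, $V\le V_L$.

*Proof.* By strong duality, choose $f$ and $\beta$ with $\sup_{m,\lambda}\mathcal L=V_L$. Since $\lambda$ is free, its coefficients vanish. Thus $f$ is a distribution under which $e(s)$ has law $\mu$.

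Let $f$ be the true distribution. Give signal $s_i$ the payoff type $e(s_i)$ and a belief proportional to $\beta_i(s_i,\cdot)$. If that vector is zero, choose the belief arbitrarily.

Let $m$ be any BIC and IR direct mechanism on this type space. Fix $i$ and $s_i$, and sum the last term of (1) over $s_{-i}$. The result is a nonnegative multiple of the slack in the constraint that $s_i$ not report $s_i^-$. If $|s_i|=1$, it is a nonnegative multiple of the slack in IR. Hence $\mathbb E_f[W]\le\mathcal L\le V_L$. ∎

### 3.3 Unrestricted payments

When prices are free, $f$ determines the remaining multipliers. Let $F_i(s)$ be the sum of $f(s_i',s_{-i})$ over all lists $s_i'$ that have $s_i$ as a prefix, including $s_i$ itself. With $t=e(s)$, define the *virtual surplus*
$$\Phi_f(s,\omega)=f(s)\Big(w(\omega,t)+\sum_iv_i(\omega,t)\Big)-\sum_i\sum_{t_i'\neq t_i}F_i(s_it_i',s_{-i})\Big(v_i(\omega,(t_i',t_{-i}))-v_i(\omega,t)\Big).$$
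Terms involving lists longer than $L$ are zero.

**Corollary 1.** If $B=\infty$, then
$$V_L=\min_f\sum_{s\in S}\max_\omega\Phi_f(s,\omega),$$
where $f$ ranges over distributions on $S$ under which $e(s)$ has law $\mu$.

*Proof.* The coefficient of $p_i(s)$ in (1) is $f(s)-\beta_i(s)+\sum_{t_i'}\beta_i(s_it_i',s_{-i})$. The supremum of $\mathcal L$ is finite exactly when $f$ has the stated marginal and all these coefficients vanish. By induction from the longest lists, the latter condition is equivalent to $\beta_i=F_i$. The coefficient of the probability of $\omega$ at $s$ is then $\Phi_f(s,\omega)$, and we maximize separately at each $s$. ∎

## 4 An Illustrative Example

### 4.1 Why ex post constraints are too strong

If beliefs can be anything, it seems that every incentive constraint must hold against every opposing type, and hence that dominant strategies are without loss. This argument assumes that each payoff type has a single action. In fact the same type may choose different actions under different beliefs.

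Consider a seller who maximizes revenue with unrestricted payments. (Scale all values down to match our normalization.) Agent 1 may receive at most one of two goods, $X$ and $Y$. His type $\mathsf x$ values only $X$, at 1. His type $\mathsf y$ values only $Y$, at 1. His type $\mathsf h$ values either good at 2. Agent 2 may receive a third good, which he values at 1 or 2. The distribution $\mu$ is uniform on $(\mathsf x,1),(\mathsf y,2),(\mathsf h,1),(\mathsf h,2)$.

Take any dominant-strategy, ex post IR mechanism. For each value of agent 2, the two possible types of agent 1 pay at most 2 in total. Agent 2 pays at most 1 against $\mathsf x$, at most 2 against $\mathsf y$, and at most 2 in total over the two profiles containing $\mathsf h$. Expected revenue is therefore at most $9/4$.

### 4.2 Two actions for one type

Now give agent 1 the following four actions. Agent 2 receives the third good if his report is at least its price.

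| Action | Agent 2 reports 1 | Agent 2 reports 2 | Price of third good |
|---|---|---|---|
| $\mathsf x$ | $X$ at price 1 | nothing | 1 |
| $\mathsf y$ | nothing | $Y$ at price 1 | 2 |
| $\mathsf{xh}$ | $X$ at price 1 | $X$ at price 2 | 1 |
| $\mathsf{yh}$ | $Y$ at price 2 | $Y$ at price 1 | 2 |

Map a list ending in $\mathsf x$ or $\mathsf y$ to that action. Map a list ending in $\mathsf h$ to $\mathsf{yh}$ if its previous entry is $\mathsf y$, and to $\mathsf{xh}$ otherwise. Map a list of agent 2 to its last entry. This satisfies the incentive constraints of $\mathrm{LP}_L$ for every $L$. Revenue at the four profiles is $2,3,2,3$, whichever of its two actions type $\mathsf h$ uses. Hence $V_L\ge5/2$.

Conversely, let $f$ be uniform on the list profiles $(\mathsf x,1),(\mathsf{xh},1),(\mathsf y,2),(\mathsf{yh},2)$. The maximum virtual surpluses there are $\frac14,\frac34,\frac24,\frac44$, and they are zero elsewhere. So $V_L=5/2$ for all $L\ge2$. By Theorem 1 below, the optimal guarantee is exactly $5/2$. This lies strictly between the dominant-strategy revenue and the full surplus of 3.

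## 5 Private Values and Arbitrary Beliefs

A solution of $\mathrm{LP}_L$ is not yet a usable mechanism. Its incentives are weak, and an agent holding a list of length $L$ cannot append his true type. We address the second problem first.

### 5.1 Tapering long lists

We fade the mechanism out as lists grow, slowly enough that appending one entry costs an agent almost nothing. A small fee per entry repays the designer for the outcomes she gives up. The lemma holds for interdependent values as well.

**Lemma 1.** For every $\kappa\in(0,1]$ there is an integer $L$ with
$$L\le 2+\frac{N+B+2}{\kappa}\quad\text{if }B<\infty,\qquad L\le (N+4)e^{2/\kappa}\quad\text{if }B=\infty,$$
for which the following holds. There are an optimal solution $(m,\lambda)$ of $\mathrm{LP}_L$ and a map $\tilde m$ from profiles of possibly empty lists of length at most $L$ to outcomes such that:

1. An agent who submits the empty list gets utility zero.
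2. $W(\tilde m(s),e(s))\ge\lambda(e(s))$ for all $s\in S$.
3. If $s_i$ does not end in $t_i$, there is a list $s_i'$ ending in $t_i$, depending only on $s_i$ and $t_i$, with
$$u_i(\tilde m(s_i',s_{-i}),t)\ge u_i(\tilde m(s),t)-2\kappa$$
whenever $e(s_{-i})=t_{-i}$. With private values, this holds for every $s_{-i}$.

*Proof.* Set $\varphi(0)=\varphi(1)=1$, and for $\ell\ge1$ set
$$\varphi(\ell+1)=\max\Big\{0,\ \varphi(\ell)-\frac{\kappa}{\Lambda+H(\ell)}\Big\}.$$
Let $L$ be the first index with $\varphi(L)=0$. If $B<\infty$, every decrement before the last is at least $\kappa/(N+B+2)$. If $B=\infty$, then
$$1>\sum_{\ell=1}^{L-2}\frac{\kappa}{N+2+2\ell}\ge\frac\kappa2\ln\frac{N+2L}{N+4}.$$
These give the two bounds on $L$.

Take $(m,\lambda)$ from Observation 2. The outcome $\tilde m(s)$ is $m(s)$ with probability $\varphi(\max_j|s_j|)$ and null otherwise. In addition, each agent $i$ pays a fee of $\kappa\max\{0,|s_i|-1\}$. This respects the subsidy cap, and part 1 is immediate.

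For part 2, let $t=e(s)$ and $\ell=\max_j|s_j|$. We have $w\ge0$, $\lambda(t)\le\Lambda$ and $1-\varphi(\ell)\le\kappa(\ell-1)/\Lambda$. Therefore
$$W(\tilde m(s),t)\ge\varphi(\ell)\lambda(t)+\kappa(\ell-1)\ge\lambda(t)-(1-\varphi(\ell))\Lambda+\kappa(\ell-1)\ge\lambda(t).$$

For part 3, suppose first that $|s_i|=L$. Agent $i$ has at least two types, so some list $s_i'$ of length $L$ ends in $t_i$. Both lists lead to the null outcome with the same fees, so he loses nothing.

Otherwise let $s_i'=s_it_i$. Let $u$ and $u'$ be his utilities under $m$ before and after the change, and let $\varphi\ge\varphi'$ be the corresponding probabilities of running $m$.

We claim that $u'\ge u$. When $e(s_{-i})=t_{-i}$, this is a constraint of $\mathrm{LP}_L$. With private values the same constraint covers all nonempty opposing lists, and if an opposing list is empty then $u=u'=0$.

The difference $\varphi-\varphi'$ is either zero or $\varphi(|s_i|)-\varphi(|s_i|+1)$. By Observation 2,
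$$\varphi'u'-\varphi u\ge-(\varphi-\varphi')u\ge-(\varphi-\varphi')H(|s_i|)\ge-\kappa .$$
His fee rises by at most $\kappa$, so he loses at most $2\kappa$ in total. ∎

### 5.2 Making the last entry truthful

A quadratic scoring rule supplies strict incentives.

**Lemma 2.** With private values, there is a map $r$ from profiles of possibly empty lists to outcomes, depending only on last entries, such that:

1. The empty list is safe.
2. If $s_i$ does not end in $t_i$, then replacing it by a list that does raises $u_i(r(s),t_i)$ by at least $\gamma/N$.
3. $W(r(s),t)\ge-\Lambda$ for all $s$ and $t$.

*Proof.* Let $d=|\Omega|$, and choose an agent $j$ uniformly at random. If his list is empty, use the null outcome. Otherwise let $x'$ be the value vector of his last entry. Select each $\omega\ne\omega_0$ with probability $(1+x'(\omega))/(2d)$, and select $\omega_0$ with the remaining probability. Charge agent $j$ the price $\|x'\|_2^2/(4d)-2$, and pay every other agent 1.

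An agent who is not chosen gets nonnegative utility, which does not depend on his own list. If agent $j$ has true value vector $x$ and a nonempty list, his utility when chosen is
$$2+\sum_\omega\frac{2x(\omega)+x(\omega)^2}{4d}-\frac{\|x-x'\|_2^2}{4d}.$$
At $x'=x$ this is at least $7/4$, and at any other report it is smaller by at least $\gamma$. Parts 1 and 2 follow. Total subsidies are at most $N+1$, which gives part 3. ∎

### 5.3 The optimal guarantee

**Theorem 1.** Suppose values are private, and let $\varepsilon\in(0,1)$. There is a mechanism $M$ whose actions are the lists of length at most $L$, where
$$L=O\Big(\frac{N^2(N+B)}{\varepsilon\gamma}\Big)\ \text{ if }B<\infty,\qquad L=\exp\Big(O\Big(\frac{N^2}{\varepsilon\gamma}\Big)\Big)\ \text{ if }B=\infty,$$
such that every list not ending in the agent's true type is dominated, and
$$V_L-\varepsilon\le G^{\rm ud}(M)\le G(M)\le V\le \mathrm{OPT}(I_L)\le V_L .$$
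Consequently, $\sup_MG^{\rm ud}(M)=\sup_MG(M)=V$.

*Proof.* Let $\delta=\varepsilon/(2\Lambda)$ and $\kappa=\delta\gamma/(3N)$. Take $L$ and $\tilde m$ from Lemma 1. The mechanism $M$ runs $r$ with probability $\delta$ and runs $\tilde m$ otherwise. The empty list is safe in both.

Suppose $s_i$ does not end in $t_i$, and switch to the list $s_i'$ of Lemma 1. Against every opposing profile, type $t_i$ gains at least $\delta\gamma/N-2\kappa>0$. So $s_i$ is dominated.

Every undominated profile at $t$ therefore satisfies $e(s)=t$. At such a profile the designer receives at least $(1-\delta)\lambda(t)-\delta\Lambda$. Averaging over $\mu$ gives
$$G^{\rm ud}(M)\ge(1-\delta)V_L-\delta\Lambda\ge V_L-\varepsilon .$$
The remaining inequalities are Observation 1 and Proposition 1. ∎

The proof is constructive. A primal solution of $\mathrm{LP}_L$ gives $M$, and a dual solution gives beliefs certifying that $M$ is within $\varepsilon$ of optimal.

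Let $\mathrm{DS}$ denote the best payoff of a dominant-strategy, ex post IR direct mechanism.

**Corollary 2.** Suppose values are private.

1. $V=\lim_LV_L$. If $B=\infty$, the optimal guarantee equals
$$\inf_f\sum_s\max_\omega\Phi_f(s,\omega),$$
over finitely supported distributions $f$ on profiles of nonempty lists whose last entries have law $\mu$.
2. The optimal guarantee is still $V$ if agents are assumed to avoid weakly dominated actions, or if the designer may select the equilibrium on each type space.
3. Exactly one of the following holds. Either for every $\varepsilon>0$ some type space has $\mathrm{OPT}(I)\le\mathrm{DS}+\varepsilon$, or some finite mechanism has $G^{\rm ud}(M)>\mathrm{DS}$.

*Proof.* Part 1 combines Theorem 1, the monotonicity of $V_L$, and Corollary 1.

For part 2, both guarantees are at least $G^{\rm ud}(M)$, so it suffices to bound them by $V$. This is immediate for equilibrium selection. For weak dominance, fix a type space and require every signal to play each action with probability at least $\eta>0$. Best responses in this game are weakly undominated. Letting $\eta\to0$ along a convergent sequence of equilibria gives an equilibrium of $M$ in weakly undominated actions. Its payoff is at most $\mathrm{OPT}(I)$.

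For part 3, a dominant-strategy, ex post IR mechanism is BIC and IR on every type space, so $\mathrm{DS}\le V$. By Theorem 1, the two alternatives are $\mathrm{DS}=V$ and $\mathrm{DS}<V$. ∎

In Chung and Ely's terminology, part 3 says that dominant strategies have a maxmin foundation exactly when they have a Bayesian foundation up to arbitrarily small error.

## 6 Interdependent Values

With general values, some assumption is needed. Suppose one agent has two equally likely types, both with all values zero, and the designer gains 1 by naming his type. Truthful reporting is an equilibrium, so $V=1$. But every mechanism also has an equilibrium in which the two types act alike, so no guarantee exceeds $1/2$.

The following version of strategic distinguishability [Bergemann and Morris, 2009] excludes such cases.

**Definition 1.** Types are *distinguishable* if there are a finite game $R$ mapping action profiles to outcomes, a labelling of each agent's actions by his payoff types, and a number $\gamma_R\in(0,1]$ with the following property. On every type space, if all signals play only actions within $\gamma_R$ of a best response, then all signals play only actions labelled by their own payoff types.

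The game $R$ need not have safe actions. By Lemma 2, private values are distinguishable, and so are sufficiently small interdependent perturbations of them.

**Theorem 2.** If types are distinguishable and $B=\infty$, then $\sup_MG(M)=V=\lim_LV_L$.

*Proof.* Let $Z_R$ bound the absolute value of all payoffs in $R$, including the designer's. Fix $\delta\in(0,1)$, and apply Lemma 1 with $\kappa=\delta\gamma_R/6$. Let $Z$ bound $|u_i(\tilde m(s),t)|$ over all $i,s,t$, and choose an integer $K$ with $2Z/K<3\kappa$.

Each agent submits an action of $R$ together with $K$ lists, one for each of $K$ rounds. With probability $\delta$ the mechanism runs $R$. Otherwise it runs $\tilde m$ on the lists of a uniformly random round.

Call an agent *off* in a round if his list for that round does not end in the label of his action in $R$. We add three transfers:

- He pays $3\kappa/K$ for each round in which he is off.
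- He pays $3\kappa$ if he is off in the earliest round in which anyone is off.
- He receives an unconditional subsidy of $\delta Z_R+6\kappa$.

Any action whose lists are all empty is safe.

Fix a type space and an equilibrium. If an agent changes only his action in $R$, his fines change by at most $6\kappa=\delta\gamma_R$. Every action played in $R$ is therefore within $\gamma_R$ of a best response, so all labels are truthful.

We show by induction on $k$ that no signal is ever off in round $k$. Suppose this holds for earlier rounds, and that some signal of agent $i$ plays an action that is off in round $k$. Replace his list in that round by the list $s_i'$ of Lemma 1. Against any opposing actions that are played, there are two cases.

- If no other agent is off in round $k$, their lists end in their true types. He loses at most $2\kappa/K$ in $\tilde m$ and saves $3\kappa/K$. His other fine cannot increase, since he was already paying it.
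- If another agent is off in round $k$, he saves the fine $3\kappa$ and loses at most $2Z/K<3\kappa$.

The deviation is strictly profitable in both cases, a contradiction.

Thus all lists end in the true types. By part 2 of Lemma 1,
$$G(M)\ge(1-\delta)V_L-\delta Z_R-N(\delta Z_R+6\kappa)\ge V_L-\delta\big(\Lambda+(N+1)Z_R+N\big).$$
Since $G(M)\le V\le V_L$ and $V_L$ is nonincreasing, letting $\delta\to0$ completes the proof. ∎

## 7 Private Values and a Common Prior

The beliefs of Proposition 1 need not come from a common prior. To obtain beliefs that do, we give all of the "append your type" constraints one multiplier, and let unrestricted payments determine the rest of the dual. Using one-step deviations with a common multiplier follows Brooks and Du [2024a]. In this section lists may repeat entries.

**Theorem 3.** Suppose values are private, $B=\infty$, and $\mu_{\min}=\min_t\mu(t)>0$. For every integer $C\ge1$ there are a mechanism $M$, whose actions are lists of length at most $C(C+1)$, and a common-prior type space $I$ such that
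$$\mathrm{OPT}(I)-G^{\rm cp}(M)\le\frac{9N\Lambda^2}{C\gamma\mu_{\min}} .$$
Consequently, $\sup_MG^{\rm cp}(M)=V^{\rm cp}$.

*Proof.* Let $L=C(C+1)$. Consider mechanisms $m$ whose actions are all lists of length at most $L$, and in which the empty list is safe. For a list profile $y$ and a type profile $t$, define
$$\Psi_m(y,t)=W(m(y),t)+C\sum_{i:\,|y_i|<L}\Big[u_i(m(y_it_i,y_{-i}),t_i)-u_i(m(y),t_i)\Big].$$

*The mechanism.* Let $V'$ be the value of the linear program
$$\max_m\sum_t\mu(t)\min_y\Psi_m(y,t).$$
In equilibrium, an agent cannot gain by appending his type whenever there is room. Under a common prior, each agent's term in $\Psi_m$ therefore has nonpositive expectation. Hence
$$G^{\rm cp}(m)\ge\sum_t\mu(t)\min_y\Psi_m(y,t).$$
By Observation 1 and the feasibility of the null mechanism, $0\le V'\le\Lambda$. An optimal solution $M$ satisfies $G^{\rm cp}(M)\ge V'$.

*The dual.* By strong duality, there is a distribution $\sigma$ over pairs $(y,t)$, with marginal $\mu$ on $t$, such that
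$$\mathbb E_\sigma[\Psi_m]\le V'\quad\text{for every such }m.\tag{2}$$
Let $f$ be its marginal on $y$. When $y_i$ is nonempty, the price $p_i(y)$ is unconstrained, so its coefficient in (2) vanishes. This says that
$$C\sum_{t:\,t_i=e(y_i)}\sigma\big((y_i^-,y_{-i}),t\big)=c(y_i)f(y),\tag{3}$$
where $c(y_i)=C+1$ if $|y_i|<L$ and $c(y_i)=1$ if $|y_i|=L$.

Agent $i$'s utility depends on $t$ only through $t_i$. We may therefore substitute (3) into the expectation:
$$\mathbb E_\sigma[\Psi_m]=\mathbb E_\sigma[W(m(y),t)]+\sum_i\sum_{y_i\ne\emptyset}c(y_i)\sum_{y_{-i}}f(y)\Big[u_i(m(y),e(y_i))-u_i(m(y_i^-,y_{-i}),e(y_i))\Big].\tag{4}$$
The inner sums are the slacks of incentive constraints for agents who share the prior $f$.

*Last entries are usually true.* Let $a_\ell=\Pr_\sigma[|y_i|=\ell]$. Summing (3) gives $Ca_{\ell-1}=(C+1)a_\ell$ for $1\le\ell<L$, and $Ca_{L-1}=a_L$. Since the $a_\ell$ sum to one,
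$$a_L=\Big(\frac{C}{C+1}\Big)^L\le e^{-C}\le\frac1C .$$
Next apply (2) to the scoring mechanism $r$ of Lemma 2. This gives
$$-\Lambda+\frac{C\gamma}{N}\sum_i\Pr_\sigma\big[|y_i|<L\text{ and }y_i\text{ does not end in }t_i\big]\le\Lambda .$$
Let $\eta$ be the probability that some list does not end in its owner's type. Combining the two bounds,
$$\eta\le\frac{2N\Lambda}{C\gamma}+\frac NC\le\frac{3N\Lambda}{C\gamma}.$$

*The type space.* Let $f_+$ be the restriction of $f$ to profiles of nonempty lists. Its total mass is at least $1-\eta$. Let $\mu'(t)$ be the mass it gives to $\{y:e(y)=t\}$. Then $\mu'(t)\le\mu(t)+\eta$. With $\rho=1/(1+\eta/\mu_{\min})$, it follows that $\rho\mu'\le\mu$.

The type space $I$ has two kinds of signals, and its common prior is as follows:

- With probability $\rho f_+(y)$, each agent $i$ observes the list $y_i$ and has payoff type $e(y_i)$.
- With probability $\mu(t)-\rho\mu'(t)$, all agents observe the profile $t$, and agent $i$ has payoff type $t_i$.

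Signals of probability zero get arbitrary beliefs. Payoff types have law $\mu$, and the second case has total probability at most $1-\rho(1-\eta)\le2\eta/\mu_{\min}$.

Take any BIC and IR direct mechanism on $I$. Restrict it to list profiles, and extend it by the null outcome whenever some list is empty. Call the result $m$. The empty list is safe in $m$, so (2) applies.

In each inner sum of (4), the terms with an empty opposing list vanish. The remaining terms have a nonnegative sum, by BIC if $|y_i|\ge2$ and by IR if $|y_i|=1$. Hence $\mathbb E_\sigma[W(m(y),t)]\le V'$. Since $w$ takes values in $[0,1]$,
$$\sum_yf_+(y)W(m(y),e(y))\le V'+\eta .$$
When $t$ is observed publicly, IR limits the designer's payoff to $\Lambda$. Altogether,
$$\mathrm{OPT}(I)\le\rho(V'+\eta)+\frac{2\Lambda\eta}{\mu_{\min}}\le G^{\rm cp}(M)+\frac{3\Lambda\eta}{\mu_{\min}} .$$
Substituting the bound on $\eta$ proves the inequality. Letting $C\to\infty$ and using Observation 1 gives the equality. ∎

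As in Corollary 2, it follows that under the hypotheses of Theorem 3, dominant strategies are worst-case optimal among common priors exactly when some common priors make them arbitrarily close to Bayesian optimal.

## 8 Conclusion

Lists of types replace direct reports when the designer does not know the agents' beliefs. With private values they suffice to approach the optimal guarantee, and the multipliers of the list program are the beliefs that show nothing better is possible. A designer facing the worst beliefs therefore gains nothing from knowing those beliefs or from selecting the equilibrium. The same conclusion holds for distinguishable interdependent values, and for private values with full support under a common prior.

Several questions remain. Our programs have size exponential in the list length, and with unrestricted payments the length in Theorem 1 is itself exponential in $1/\varepsilon$. We do not know whether this is necessary, or when the optimal guarantee is attained exactly. Our mechanisms offer safe actions, but they need not be ex post IR. Finally, we have not treated common priors without full support or with interdependent values.
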